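\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{thm}[equation]{Theorem}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Li}{{\rm Li}}
\newcommand{\im}{{\rm im}}
\newcommand{\coker}{{\rm coker}}
\newcommand{\Fil}{{\rm Fil}}

\begin{document}

\title[The rank filtration in positive characteristic]
{The rank filtration on the $K$-theory of fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Suslin's rank conjecture for the steps $r\geq n-3$ of the rank
filtration on $K_n(F)$, for every infinite field $F$ of positive
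characteristic. In particular the conjecture holds for $K_4$ and $K_5$ of
such fields.
\end{abstract}
\maketitle

\section*{Introduction}

Let $F$ be an infinite field and $\GL_N=\GL_N(F)$. All homology groups and
$K$-groups are taken with rational coefficients. The Hurewicz map
identifies $K_n(F)$, $n\geq 1$, with the primitive elements of $H_n(\GL)$
(\cite{MilnorMoore}), and the rank filtration is defined by
\[
 \Fil_r K_n(F):=K_n(F)\cap \im\bigl(H_n(\GL_r)\to H_n(\GL)\bigr).
\]
There is also the decomposition $K_n(F)=\oplus_j K_n^{(j)}(F)$ into
eigenspaces of the Adams operations. Suslin's rank conjecture (see
\cite{BorelYang}, \cite{deJeu}) predicts that the rank filtration is
complementary to the $\gamma$-filtration:
\[
 K_n(F)=\Fil_r K_n(F)\oplus \bigoplus_{j>r}K_n^{(j)}(F).
\]
For $r\geq n-1$ this follows from Suslin's stability theorem \cite{Suslin},
and the case $r\leq 1$ is formal. Borel and Yang proved the conjecture for
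number fields other than $\Q$ \cite{BorelYang}. For global function fields
it follows from Harder's vanishing theorem \cite{Harder}. In this article
we prove the next two cases, $r=n-2$ and $r=n-3$, for all $n$ and all
infinite fields of positive characteristic.

\begin{thm*}[Theorem \ref{thm}]
Let $F$ be an infinite field of characteristic $p>0$, and let $n\geq 1$,
$r\geq 0$. If $r\geq n-3$ then
\[
 \Fil_r K_n(F)=\bigoplus_{j\leq r}K_n^{(j)}(F).
\]
If $n\leq 5$ then this equality holds for every $r$.
\end{thm*}

For example, $K_4^{(2)}(F)$ and $K_5^{(2)}(F)$ come from the homology of
$\GL_2$, the groups $K_5^{(3)}(F)$ and $K_6^{(3)}(F)$ from $\GL_3$, and
$K_7^{(4)}(F)$ from $\GL_4$. The conjectures of Beilinson and Parshin
predict that these five groups vanish. This is not known, and we assume no
conjecture. The theorem falls short of the full rank conjecture: it says
nothing about $2\leq r\leq n-4$, or about characteristic zero.

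We show that the eigenvalues of the Frobenius of $F$ on
$H_n(\GL_N,\GL_{N-1})$ are powers $p^j$ with $j\geq N$, provided that
$n\leq N+2$ (Proposition \ref{prop:relative}). By Hiller and Kratzer the
Frobenius acts on $K_n^{(j)}(F)$ by $p^j$, so the obstructions to lowering
the rank of a class of weight $j<N$ vanish. To find the eigenvalues we use
the $E_\infty$-cells of Galatius, Kupers and Randal-Williams \cite{GKRW}
and the description of the cells of rank $3$ and degree $5$ by Kupers,
Rudenko and Sierra \cite{KRS}.

The paper \cite{KRS} is the closest earlier work. It describes weight three
parts of $K_4$ and $K_5$ by means of Rognes' rank spectral sequence
\cite{Rognes}. Rognes' filtration is different from Suslin's: it is defined
modulo decomposable homology classes, and for instance all Milnor symbols
lie in its first step.

\section{Cells}

\subsection{}
In this section $F$ is any infinite field. The block sum of matrices makes
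$\oplus_{N\geq 0}C_*(\GL_N)$ an $E_\infty$-algebra, graded by the
\emph{rank} $N$ and the homological \emph{degree} $n$. Since we work over
$\Q$, it has a minimal model
\[
 R=\Q[\sigma]\otimes \Lambda W, \qquad W=\bigoplus_{N,n\geq 1}W_{N,n}(F).
\]
Here $\Lambda$ denotes the free graded commutative algebra, $\sigma$ has
rank $1$ and degree $0$, and the differential preserves the rank and takes
values in the square of the ideal $(\sigma,W)$. The part $R_N$ of rank $N$
computes $H_*(\GL_N)$, and multiplication by $\sigma$ induces the
stabilization maps.

The space $\Q\sigma\oplus W$ of indecomposables is the $E_\infty$-homology.
An embedding of fields induces a morphism of minimal models, unique up to
homotopy. It maps $\sigma$ to $\sigma$, and on indecomposables it is the
natural map. Thus $W_{N,n}(F)$ is a functor of $F$. In rank one we have
\begin{equation}\label{rankone}
 W_{1,n}(F)=H_n(F^\times)=\textstyle\bigwedge^n (F^\times\otimes\Q),
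 \quad n\geq 1.
\end{equation}

We use two results on the cells of higher rank. The first is the rational
form of the vanishing theorem of \cite{GKRW}:
\begin{equation}\label{vanishing}
 W_{N,n}(F)=0 \quad\text{for $n<2N-1$.}
\end{equation}
The second concerns the Goncharov Lie coalgebra
$\mathcal{G}_N(F)=W_{N,2N-1}(F)$ of \cite{KRS}. There $\mathcal{G}_3(F)$ is
identified with Goncharov's group $B_3(F)\otimes \Q$. We need only the
following part of this:
\begin{equation}\label{trilog}
 W_{3,5}(F) \text{ is spanned by the elements } \Li_3(a),\ a\in F,
\end{equation}
and these elements are compatible with embeddings of fields.

By (\ref{vanishing}) every generator in $W$ has $n\geq N$, and those with
$n-N\leq 2$ lie in
\begin{equation}\label{list}
 W_{1,1},\quad W_{1,2},\quad W_{1,3},\quad W_{2,3},\quad W_{2,4},
 \quad W_{3,5}.
\end{equation}

\subsection{}
We set $\overline{R}:=R/\sigma R$; as an algebra this is $\Lambda W$. Since
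$\sigma$ is not a zero divisor, there is a natural exact sequence
\begin{equation}\label{les}
 H_{n+1}(\overline{R}_N)\to H_n(\GL_{N-1})\to H_n(\GL_N)\to
 H_n(\overline{R}_N)\to\dots,
\end{equation}
and $H_n(\overline{R}_N)\cong H_n(\GL_N,\GL_{N-1})$.

Next we set $S:=R/(\sigma-1)R$. As a complex, $S$ is the colimit of the
$R_N$ under multiplication by $\sigma$. Hence $H_*(S)=H_*(\GL)$ with the
Pontryagin product. As an algebra $S$ is again $\Lambda W$. Let $S_+$ be
the ideal of elements of positive degree, and consider the complex
\[
 L:=S_+/S_+^2.
\]
We denote by $L_{\leq N}\subset L$ the subcomplex which is the image of the
elements of $R_N$ of positive degree. It is spanned by the generators of
rank at most $N$, and $L_{\leq N}/L_{\leq N-1}=W_{N,*}$ naturally. By
minimality, a term of $dw$ which is linear in $W$ is divisible by $\sigma$,
for every $w\in W$. Therefore
\begin{equation}\label{lowers}
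 d(L_{\leq N})\subset L_{\leq N-1}.
\end{equation}

The next lemma is the low degree part of the rational rank spectral
sequence (\cite{Rognes}, \cite{KRS}). We include a proof to make its
naturality visible.

\begin{lemma}\label{lem:lowdegree}
There are a map $\partial:W_{3,5}(F)\to W_{2,4}(F)$ and sequences
\begin{gather*}
 K_3(F)\to W_{2,3}(F)\to W_{1,2}(F),\\
 K_4(F)\to \coker(\partial)\to W_{1,3}(F),
\end{gather*}
which are exact in the middle. All maps are natural in $F$.
\begin{proof}
The algebra $H_*(S)$ is the free graded commutative algebra on
$K_{>0}(F)$ (\cite{MilnorMoore}). Choosing cycles that represent a basis of
$K_{>0}(F)$, we get a quasi-isomorphism $(\Lambda K_{>0}(F),0)\to S$. Both
algebras are free on generators of positive degree, hence cofibrant, so the
induced map of indecomposables is a quasi-isomorphism. It follows that the
natural map
\[
 K_n(F)\subset H_n(S)\to H_n(L),\quad n\geq 1,
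\]
is an isomorphism.

By (\ref{lowers}) the complex $L_{\leq 1}=W_{1,*}$ has zero differential.
Thus we have exact sequences
\[
 K_n(F)\to H_n(L/L_{\leq 1})\to W_{1,n-1}.
\]
By (\ref{vanishing}), in degrees $\leq 5$ the complex $L/L_{\leq 1}$ is
built from $W_{2,3}$, $W_{2,4}$, $W_{2,5}$ and $W_{3,5}$. By (\ref{lowers})
the only component of the differential in these degrees that can be
non-zero is a map $\partial:W_{3,5}\to W_{2,4}$. Therefore
$H_3(L/L_{\leq 1})=W_{2,3}$ and $H_4(L/L_{\leq 1})=\coker(\partial)$.
\end{proof}
\end{lemma}

\section{Weights}

\subsection{}
From now on $F$ has characteristic $p>0$. We denote by $\varphi$ the
Frobenius $x\mapsto x^p$ of $F$ and all maps induced by it. We do not
assume that $F$ is perfect. We fix an endomorphism $\varphi$ of $R$ induced
by the Frobenius. It fixes $\sigma$ and so acts on $\overline{R}$.

For a $\Q[\varphi]$-module $M$, let $M^{(j)}$ be the set of elements
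annihilated by a power of $\varphi-p^j$. We say that $M$ \emph{has weights
$\geq w$} if $M=\oplus_{j\geq w}M^{(j)}$. Equivalently, every element of
$M$ is annihilated by a product of factors $\varphi-p^j$ with $j\geq w$.
The second description shows that the property passes to submodules,
quotients, sums and extensions. If $M$ has weights $\geq w$ and $M'$ has
weights $\geq w'$, then $M\otimes_\Q M'$ has weights $\geq w+w'$.

By (\ref{rankone}), $\varphi$ acts on $W_{1,n}$ by $p^n$. On $K_n(F)$ it
acts as the Adams operation $\psi^p$ (\cite{Hiller}, \cite{Kratzer}), so
that
\begin{equation}\label{adams}
 \varphi=p^j \quad\text{on } K_n^{(j)}(F).
\end{equation}
For $n\geq 2$ we have $K_n^{(j)}(F)=0$ unless $2\leq j\leq n$
(\cite{Kratzer}, \cite{Soule}). Hence
\begin{equation}\label{Kweights}
 K_n(F) \text{ has weights } \geq 2 \quad\text{for } n\geq 2.
\end{equation}

Let $D\subset \overline{R}$ be the square of the ideal generated by $W$.
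The powers of that ideal are stable under $\varphi$. They give a finite
filtration of the part $\overline{R}_{N,n}$ of rank $N\geq 1$ and degree
$n$, whose graded pieces are sums of quotients of the $\Q[\varphi]$-modules
\begin{equation}\label{words}
 W_{N_1,n_1}\otimes\dots\otimes W_{N_k,n_k},\qquad
 \sum_i N_i=N,\quad \sum_i n_i=n.
\end{equation}
For $D_{N,n}$ only the terms with $k\geq 2$ occur.

\subsection{}
We first treat small fields. The Goncharov Lie coalgebra of such fields is
also studied in \cite{KRS2}.

\begin{lemma}\label{lem:global}
Let $k$ be a global field of characteristic $p$, or an infinite algebraic
extension of $\F_p$. Then $W_{N,n}(k)$ has weights $\geq N$ for all $N,n$.
\begin{proof}
We claim that $H_n(\SL_N(k))=0$ for $n>0$. If $k$ is algebraic over $\F_p$
then $\SL_N(k)$ is locally finite, and the claim is clear. Let $k$ be
global, $N\geq 2$, and let $\mathcal{O}_T$ be the ring of $T$-integers for
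a finite non-empty set $T$ of places. By Harder's theorem \cite{Harder},
the rational homology of $\SL_N(\mathcal{O}_T)$ vanishes in degrees
$0<n<(N-1)|T|$. The claim follows by passing to the limit over $T$.

Consequently the determinant induces an isomorphism
$H_*(\GL_N(k))\cong H_*(k^\times)$ for every $N\geq 1$. By (\ref{les}) the
complex $\overline{R}_N$ of the field $k$ is acyclic for $N\geq 2$. The
quotient $\overline{R}_N/D_N=W_{N,*}(k)$ has zero differential. Therefore
\[
 W_{N,n}(k)\cong H_{n-1}(D_N) \quad\text{for } N\geq 2,
\]
compatibly with $\varphi$.

We conclude by induction on $N$. The case $N=1$ is (\ref{rankone}). For
$N\geq 2$, the complex $D_N$ is built from modules (\ref{words}) in which
all $N_i<N$. These have weights $\geq \sum_i N_i=N$ by induction.
\end{proof}
\end{lemma}

\begin{proposition}\label{prop:cells}
Let $F$ be an infinite field of characteristic $p$. If $n\leq N+2$ then
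$W_{N,n}(F)$ has weights $\geq N$.
\begin{proof}
We go through the list (\ref{list}). For $N=1$ the assertion follows from
(\ref{rankone}).

Consider $W_{3,5}$. Every $a\in F$ is contained in a subfield $k\subset F$
as in Lemma \ref{lem:global}. Indeed, if $F$ is algebraic over $\F_p$ we
take $k=F$. If $a$ is transcendental over $\F_p$ we take $k=\F_p(a)$. In
the remaining case we take $k=\F_p(a,t)$ with $t\in F$ transcendental. The
element $\Li_3(a)$ lies in the image of $W_{3,5}(k)\to W_{3,5}(F)$. This
map commutes with $\varphi$, because the Frobenius commutes with every
embedding of fields. By (\ref{trilog}) the module $W_{3,5}(F)$ is the sum
of these images, and so it has weights $\geq 3$.

The modules $K_3(F)$ and $W_{1,2}(F)$ have weights $\geq 2$, by
(\ref{Kweights}) and (\ref{rankone}). The first sequence of Lemma
\ref{lem:lowdegree} shows that $W_{2,3}(F)$ has weights $\geq 2$.

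In the same way, the second sequence shows that $\coker(\partial)$ has
weights $\geq 2$. The image of $\partial$ is a quotient of $W_{3,5}(F)$ and
has weights $\geq 3$. Hence $W_{2,4}(F)$ has weights $\geq 2$.
\end{proof}
\end{proposition}

Note that the proof does not need a description of $W_{2,4}(F)$ by
generators.

\begin{proposition}\label{prop:relative}
Let $N\geq 1$. If $n\leq N+2$ then $H_n(\overline{R}_N)$ has weights
$\geq N$.
\begin{proof}
It suffices to prove this for $\overline{R}_{N,n}$, hence for the modules
(\ref{words}). In a non-zero module of this form the integers $n_i-N_i$ are
non-negative and their sum is $n-N\leq 2$. Thus Proposition
\ref{prop:cells} applies to every factor, and the tensor product has
weights $\geq \sum_i N_i=N$.
\end{proof}
\end{proposition}

\section{The rank filtration}

\subsection{}
One inclusion is well known, and holds in every characteristic.

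\begin{lemma}\label{lem:easy}
For all $n\geq 1$ and $r\geq 0$ we have
$\Fil_rK_n(F)\subset \oplus_{j\leq r}K_n^{(j)}(F)$.
\begin{proof}
We use the construction of the operations $\gamma^j$ in \cite{Hiller},
\cite{Kratzer}. They are induced by self-maps of $B\GL^+$ whose
restrictions to $B\GL_r$ are attached to the virtual representations
$\gamma^j(V-r)$, where $V$ is the standard representation. For $j>r$ we
have
\[
 \gamma^j(V-r)=\lambda^j\bigl(V+(j-1-r)\bigr)=0,
\]
since this is the $j$-th exterior power of a representation of dimension
$j-1$. Thus $\gamma^j$ annihilates the image of $H_n(\GL_r)$. As the
Hurewicz map is natural and injective, $\gamma^j(x)=0$ for all
$x\in \Fil_rK_n(F)$ and $j>r$.

The operation $\gamma^j$ is additive on $K_n(F)$. It vanishes on
$K_n^{(i)}(F)$ for $i<j$, and it is multiplication by $(-1)^{j-1}(j-1)!$ on
$K_n^{(j)}(F)$. If $x\neq 0$ and $j$ is the largest index for which $x$ has
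a non-zero component, then $\gamma^j(x)\neq 0$. Hence $j\leq r$.
\end{proof}
\end{lemma}

\begin{thm}\label{thm}
Let $F$ be an infinite field of characteristic $p>0$, and let $n\geq 1$,
$r\geq 0$. If $r\geq n-3$ then
\[
 \Fil_r K_n(F)=\bigoplus_{j\leq r}K_n^{(j)}(F).
\]
If $n\leq 5$ then this equality holds for every $r$.
\begin{proof}
Let $A_N\subset H_n(\GL)$ be the image of $H_n(\GL_N)$. The $A_N$ are
stable under $\varphi$ and their union is $H_n(\GL)$. By (\ref{les}), the
module $A_N/A_{N-1}$ is a subquotient of $H_n(\overline{R}_N)$.

Suppose that $r\geq n-3$. For $N\geq r+1$ we have $n\leq N+2$, so
$A_N/A_{N-1}$ has weights $\geq N$ by Proposition \ref{prop:relative}. It
follows that
\begin{equation}\label{quotient}
 H_n(\GL)/A_r \text{ has weights } \geq r+1.
\end{equation}
In particular $\varphi-p^j$ is injective on $H_n(\GL)/A_r$ for $j\leq r$.
By (\ref{adams}) it annihilates $K_n^{(j)}(F)$. Hence
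$K_n^{(j)}(F)\subset A_r$ for $j\leq r$. Together with Lemma
\ref{lem:easy} this proves the equality.

If $n\leq 5$ and $r<n-3$, then $n\geq 4$ and $r\leq 1$. In this case the
right hand side is zero by (\ref{adams}) and (\ref{Kweights}), and so is
the left hand side by Lemma \ref{lem:easy}.
\end{proof}
\end{thm}

\subsection{Stability in a fixed weight}
The Frobenius acts on $H_*(\GL)=\Lambda K_{>0}(F)$ by an algebra
endomorphism. Thus $H_n(\GL)$ is the direct sum of the spaces
$H_n(\GL)^{(j)}$, and $H_n(\GL)^{(j)}$ is spanned by the Pontryagin
products of classes of total degree $n$ and total weight $j$. By Suslin's
theorem $H_n(\GL_N)$ is stable from $N=n$ on. The part of weight $j$ is
reached earlier.

\begin{corollary}\label{cor:stability}
Let $F$ be an infinite field of characteristic $p$, and $0\leq j\leq r$.
\begin{enumerate}
\item If $r\geq n-3$ then the image of $H_n(\GL_r)\to H_n(\GL)$ contains
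      $H_n(\GL)^{(j)}$.
\item If $r\geq n-2$ then $H_n(\GL_r)^{(j)}\to H_n(\GL)^{(j)}$ is an
      isomorphism.
\end{enumerate}
\begin{proof}
The first assertion follows from (\ref{quotient}). For the second, let
$N\geq r+1$, so that $n+1\leq N+2$. By (\ref{les}) and Proposition
\ref{prop:relative}, the kernel and the cokernel of
$H_n(\GL_{N-1})\to H_n(\GL_N)$ have weights $\geq N>j$. Hence
$\varphi-p^j$ is bijective on both. This implies that
$H_n(\GL_{N-1})^{(j)}\to H_n(\GL_N)^{(j)}$ is an isomorphism, and we pass
to the limit over $N$.
\end{proof}
\end{corollary}

A product of two or more classes of total weight $2$ has degree $2$. Thus
$H_4(\GL)^{(2)}=K_4^{(2)}(F)$, and we obtain
\[
 K_4^{(2)}(F)\cong H_4(\GL_2)^{(2)}.
\]
So the Beilinson--Soul\'e vanishing $K_4^{(2)}(F)=0$ holds if and only if
$p^2$ is not an eigenvalue of the Frobenius on $H_4(\GL_2)$.

\subsection{The remaining cases}
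The bound $r\geq n-3$ enters only through Proposition \ref{prop:cells}. If
$W_{N,m}(F)$ has weights $\geq N$ whenever $m-N<e$, then the proofs of
Proposition \ref{prop:relative} and Theorem \ref{thm} give the rank
conjecture for $r\geq n-e$. For $e=4$ this hypothesis would have to be
verified for $W_{2,5}$, $W_{3,6}$ and $W_{4,7}$, which we have not been
able to do. The first case left open in characteristic $p$ is whether
$K_6^{(2)}(F)$ comes from $H_6(\GL_2)$.

\end{document}
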